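\documentclass[oneside, a4paper]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\germ}{germ}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
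\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oP}{\overline{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\on}{\overline{\mathfrak{n}}}

\title{On Harish-Chandra's Admissibility Theorem in Natural Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth mod $p$ representation of type $\mathrm{FP}_\infty$ of a $p$-adic reductive group is admissible if and only if the split centre of every Levi subgroup acts locally finitely on its derived Jacquet modules. This is a mod $p$ version of the admissibility theorem of Harish-Chandra, Jacquet and Bernstein.
The proof rests on a filtration of derived smooth induction from a compact open subgroup by parabolic inductions. The same filtration gives a finiteness theorem for extensions of admissible representations and a duality theorem for cuspidal complexes.
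\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be the group of rational points of a connected reductive group over a finite extension $F$ of $\Qp$. With complex coefficients, admissibility is proved through Jacquet modules. By the work of Harish-Chandra and Jacquet, a representation whose proper Jacquet modules vanish has matrix coefficients that are compactly supported modulo the centre. It is therefore admissible once it is finitely generated and the centre acts locally finitely. More generally, a finitely generated representation is admissible if it has only finitely many exponents along each parabolic subgroup, see \cite{ber} and \cite{ren}.

Now let the coefficient field $k$ have characteristic $p$. Then irreducible representations need not be admissible \cite{le}, and the classical criterion fails. For instance, when $F \neq \Qp$ is unramified, the universal supersingular representations of $\mathrm{GL}_2(F)$ are finitely presented and have no Jacquet module, but they are not admissible, see \cite[\S 2]{ahhv} and compare \cite{fllmr}. The Jacquet functor is moreover no longer exact. For a parabolic subgroup $P = MN$, Heyer \cite{hey} has constructed its derived version
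\[
    \bbL_P^G \colon \cD(G) \longrightarrow \cD(M)
\]
on the derived category of smooth representations, and has shown that it preserves admissibility. Hoff, Meier and Spie\ss, together with Heyer, have proved Second Adjointness for this functor and have identified it with the derived functor of Emerton's ordinary parts, up to twist and shift \cite{hms}. Both results concern complexes whose cohomology is already known to be admissible or locally admissible.

Our main result goes in the opposite direction. We call a complex \emph{Jacquet-finite} if, for every parabolic subgroup $P = MN$ including $P = G$, the split centre $A_M$ of $M$ acts locally finitely on the cohomology of its image under $\bbL_P^G$. The role of finite generation is played by the complexes \emph{of finite type} defined in Section~\ref{sec-setup}. They include the compact objects of $\cD(G)$, which we call \emph{perfect}, and the representations of type $\mathrm{FP}_\infty$.

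\begin{theoremletter}[\ref{thm-criterion}] \label{thm-A}
    For a complex $V$ of finite type the following are equivalent.
    \begin{enumerate}
        \item The cohomology of $V$ is admissible.
        \item The cohomology of $V$ is locally admissible.
        \item $V$ is Jacquet-finite.
    \end{enumerate}
\end{theoremletter}

There is no restriction on $G$, $F$ or $p$. Call $V$ \emph{cuspidal} if $\bbL_P^G V = 0$ for all $P \neq G$. If $G$ has compact centre, the theorem says in particular that \emph{cuspidal complexes of finite type are admissible}. It also locates the failure of the classical criterion in the examples above: it is caused entirely by the higher Jacquet modules. For $\mathrm{SL}_2(\Qp)$ these are controlled by the ordinary Jacquet module, and the classical statement holds literally for finitely presented representations (Corollary~\ref{cor-sl2}). This gives a proof without computation of the admissibility of the universal supersingular representations of $\mathrm{GL}_2(\Qp)$, a theorem of Breuil \cite{bre}.

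Our method also yields the following. In neither part is $V$ assumed to be of finite type.

\begin{theoremletter}[\ref{thm-finite}, \ref{thm-cuspidal}] \label{thm-B}
    \leavevmode
    \begin{enumerate}
        \item Let $V$ be a bounded complex with admissible cohomology and let $C$ be perfect. Then $\bigoplus_a \Ext_G^a(V, C)$ is finite-dimensional.
        \item Suppose that $G$ has compact centre and that $V$ is cuspidal. Let $U \subseteq G$ be a compact open subgroup without elements of order $p$, and let $W$ be a finite-dimensional smooth $U$-representation. Then
        \[
            \bbR\Hom_G\bigl(V, \ind_U^G W\bigr) \, \simeq \, \bbR\Hom_U(V, W) \, .
        \]
    \end{enumerate}
\end{theoremletter}

The second part is the mod $p$ form of the compactness of matrix coefficients. Both theorems follow from a description of the derived functors of smooth induction from a small compact open subgroup $K$. Let $P_J = M_J N_J$ be the standard parabolic subgroups, indexed by sets $J$ of simple roots in such a way that $P_\emptyset = G$.

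\begin{theoremletter}[\ref{thm-filtration}] \label{thm-C}
    For every $i \geq 0$ the representation $\bbR^i \Ind_K^G \one$ has a finite filtration with graded pieces $\Ind_{P_J}^G \cG_J^i$, one for each $J$. Here $\cG_J^i$ is an explicit smooth $M_J$-representation, consisting of germs at infinity of families of cohomology classes on $\oN_J \backslash G/K$.
\end{theoremletter}

To prove this, in Section~\ref{sec-comparison}, we regard $\bbR^i \Ind_K^G \one$ as equivariant cohomology of the set $G/K$ and filter it by the directions in which the support of a class is unbounded. The representations $\cG_J^i$ have uncountable dimension in general. In Section~\ref{sec-germs} we show that a Jacquet-finite complex cannot distinguish them, up to a shift, from finite sums of small inductions. If $V$ is also of finite type, then $\Ext_K^a(V, \one)$ consequently has countable dimension. But it is the full dual of a cohomology group of $K$ with coefficients in $V$, so that group is finite-dimensional.

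Over $\mathbb{C}$, describing functions on $G$ near infinity by parabolic data is an idea of Bernstein, developed in \cite{bk} and \cite{sv}. It is applied to duality in \cite{bbk}, where the theorem of Schneider and Stuhler \cite{scst} is recovered. Theorem~\ref{thm-C} is modelled on these works. The functors $\bbR^i \Ind_K^G$ were first studied by Schneider and Sorensen \cite{ss2}, and we follow them in computing with uniform subgroups. They have also characterized admissibility by reflexivity \cite{ss1}, which is close in spirit to our last step.

We do not settle the question left open in \cite{hms}, namely Emerton's conjecture \cite[Conjecture 3.7.2]{em2} in its original form for the category of locally admissible representations. Nor does Theorem~\ref{thm-A} apply to arbitrary finitely generated representations.

\section{Setup and Notation} \label{sec-setup}

\subsection*{Smooth representations}

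Fix a field $k$ of characteristic $p$. All representations are smooth and $k$-linear, and $\one$ is the trivial one. For a $p$-adic Lie group $H$ we write $\cD(H)$ for their unbounded derived category and $\Ext_H^a(V, V') = \Hom_{\cD(H)}(V, V'[a])$. For a compact open subgroup $U \subseteq H$, restriction has the exact left adjoint $\ind_U^H$ and the right adjoint $\Ind_U^H$, which is only left exact.

Let $U$ be a torsionfree open pro-$p$ subgroup of dimension $n$. We use the following standard facts.
\begin{enumerate}
    \item[(R1)] The object $\ind_U^H \one$ is a compact generator of $\cD(H)$, see \cite{sch}. The compact objects, called \emph{perfect}, thus form the thick subcategory that it generates.
    \item[(R2)] For $V \in \cD(U)$, Poincar\'e duality gives $\Ext_U^a(V, \one) \cong H^{n-a}(U, V)^*$.
    \item[(R3)] A bounded complex $V$ has admissible cohomology if and only if all $H^a(U, V)$ are finite-dimensional, see \cite{ss1}.
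\end{enumerate}

\subsection*{Complexes of finite type}

Consider the bounded above complexes whose terms are finite direct sums of representations $\ind_U^G W$, with $U$ compact open and $W$ finite-dimensional. We say that $V \in \cD(G)$ is \emph{of finite type} if it has bounded cohomology and lies in the thick subcategory generated by these complexes. A representation with a resolution of this form is said to be of type $\mathrm{FP}_\infty$. We need only one property.

\begin{lemma} \label{lem-countable}
    If $V$ is of finite type and $E$ is a representation of countable dimension, then $\Ext_G^a(V, E)$ has countable dimension for all $a$.
\end{lemma}

\begin{proof}
    The group $\Ext_G^a(\ind_U^G W, E) = H^a(U, W^* \otimes E)$ is a countable colimit of finite-dimensional spaces. The claim passes to bounded above complexes by the hypercohomology spectral sequence, and then to cones and direct summands.
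\end{proof}

\subsection*{Algebraic Groups}

Fix a maximal split torus $A$, a minimal parabolic subgroup containing it, the set $\Delta$ of simple roots and a uniformizer $\varpi$. Let $K_0$ be the stabilizer of a special point in the apartment of $A$. For $\alpha \in \Delta$ choose a cocharacter $\mu_\alpha$ of $A$ that pairs positively with $\alpha$ and trivially with the other simple roots, and put $z_\alpha = \mu_\alpha(\varpi^{-1})$.

For $J \subseteq \Delta$ let $P_J = M_J N_J$ be the standard parabolic subgroup such that $M_J$ is the centralizer of the $\mu_\alpha$ with $\alpha \in J$. Its opposite is $\oP_J = M_J \oN_J$, and $G = P_J K_0 = \oP_J K_0$. Let $\Lambda_J \subseteq A_{M_J}$ be generated by the $z_\alpha$ with $\alpha \in J$ and by the values at $\varpi$ of the cocharacters of $A_G$. It is a discrete free abelian group of rank $r_J = \dim A_{M_J}$.

For $t \in \Lambda_\Delta$ let $m_\alpha(t)$ be the exponent of $z_\alpha$ in $t$. Let $\Lambda_J^+ \subseteq \Lambda_J$ be the monoid where all these exponents are non-negative. We say that a statement holds \emph{for $t \gg 0$ in $\Lambda_J$} if it holds whenever all $m_\alpha(t)$ with $\alpha \in J$ are sufficiently large. There is no condition on the central component of $t$. As these exponents grow, conjugation by $t$ contracts $\oN_J$ and conjugation by $t^{-1}$ contracts $N_J$. The Cartan decomposition \cite[3.3.3]{tits} has the following consequences.
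\begin{enumerate}
    \item[(C1)] We have $G = K_0 \Lambda_\Delta^+ \Omega_0$ for a compact set $\Omega_0$.
    \item[(C2)] Let $\Omega \subseteq G$ be compact. The differences $m_\alpha(t) - m_\alpha(t')$ are bounded for $t, t' \in \Lambda_\Delta^+$ with $t' \in \Omega t \Omega$.
\end{enumerate}
For (C2) one compares operator norms in representations of the adjoint group whose highest weights are multiples of the fundamental weights.

Let $L$ be a $K_0$-stable $\bbZ_p$-lattice in the Lie algebra of $G$ that is the sum of its intersections with the weight spaces of $A$. One may take a multiple of the Lie algebra of the parahoric group scheme. We take $L$ so small that $[L, L] \subseteq p^2 L$, that the exponential series in a faithful representation converges on $L$, and that $\exp L \subseteq K_0$. The groups $U_j = \exp(p^j L)$ for $j \geq 0$ are then uniform, normal in $K_0$, and Iwahori-decomposed with respect to every $P_J$. We put
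\[
    K = U_0 \, , \qquad X = G/K \, , \qquad n = \dim_{\Qp} G \, .
\]
The stabilizer of $x = gK$ is $G_x = \exp L_x$ with $L_x = \Ad(g) L$. It acts trivially on $L_x/pL_x$.

The groups $U_j \cap G_x$ and $\oN_J \cap G_x$ are uniform, and their Lie lattices are the corresponding intersections. By Lazard's theorem (see \cite[Theorem 5.1.5]{sw}), a uniform group $H$ with Lie lattice $\mathfrak{h}$ satisfies
\begin{equation} \label{eq-lazard}
    H^i(H, k) \, \cong \, \textstyle\bigwedge^i_k \Hom_{\bbZ_p}(\mathfrak{h}, k) \, ,
\end{equation}
functorially in $H$.

\subsection*{Jacquet functors}

For a parabolic subgroup $P = MN$ the functor $\bbL_P^G$ is the left adjoint of $\Ind_P^G \colon \cD(M) \to \cD(G)$. It preserves bounded complexes with admissible cohomology \cite{hey}. By \cite[Lemma A.3]{hms} it is given by
\begin{equation} \label{eq-jacquet}
    \bbL_P^G V \, \simeq \, \omega \otimes \ind_{M^+}^M \bbR\Gamma(N_0, V) \, .
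\end{equation}
Here $N_0 \subseteq N$ is a compact open subgroup, $M^+$ is the monoid contracting it, and $\omega$ is a character placed in degree $-\dim_{\Qp} N$. For a representation $V$ the cohomology of $\bbL_P^G V$ lies in degrees between $-\dim_{\Qp} N$ and $0$, and in degree $0$ it is $V_N$.

\section{Comparing Smooth Induction with Parabolic Induction} \label{sec-comparison}

Fix $i \geq 0$ and put $\cF = \bbR^i \Ind_K^G \one$. In this section we prove Theorem~\ref{thm-C}.

For a closed subgroup $H \subseteq G$ let $H^i_H(X)$ be the space of families
\[
    c = \bigl(c(x)\bigr)_{x \in X} \, , \qquad c(x) \in H^i(H \cap G_x, k) \, ,
\]
such that $c(hx) = h \cdot c(x)$ for $h \in H$, where $h$ acts by conjugation. Inner automorphisms act trivially on cohomology, so such a family may be prescribed freely on a set of representatives of $H \backslash X$. Families can be restricted pointwise to subgroups of $H$. An element $g \in G$ maps $H^i_H(X)$ to $H^i_{gHg^{-1}}(X)$ by $(gc)(x) = g \cdot c(g^{-1} x)$.

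We have an isomorphism of $G$-representations
\[
    \cF \, \cong \, \colim_j H^i_{U_j}(X) \, ,
\]
compare \cite{ss2}. Indeed, let $I^\bullet$ be an injective resolution of $\one$ over $K$. By the Mackey decomposition, $(\Ind_K^G I^\bullet)^{U_j}$ is the product of the complexes $(I^\bullet)^{K \cap g^{-1} U_j g}$ over $g \in U_j \backslash G/K$. These compute the cohomology of the stabilizers, and we pass to the colimit over $j$.

\subsection{The filtration by supports}

For $J \subseteq \Delta$ and a finite subset $Y \subseteq X$ put $S(J, Y) = K_0 \Lambda_J^+ Y$.

\begin{lemma} \label{lem-supports}
    Let $Y \subseteq X$ be finite and let $J, J' \subseteq \Delta$.
    \begin{enumerate}
        \item For $g \in G$ there is a finite $Y'$ with $g S(J, Y) \subseteq S(J, Y')$.
        \item There is a finite $Y'$ with $S(J, Y) \cap S(J', Y) \subseteq S(J \cap J', Y')$.
        \item If $J' \subsetneq J$ and $y \in X$, then $ty \notin S(J', Y)$ for $t \gg 0$ in $\Lambda_J$.
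    \end{enumerate}
\end{lemma}

\begin{proof}
    For (1), write a point of $g S(J, Y)$ as $h t' y_0$ with $h \in K_0$, $t' \in \Lambda_\Delta^+$ and $y_0$ in a fixed finite set, using (C1). By (C2) the exponents $m_\alpha(t')$ with $\alpha \notin J$ are bounded, so their contribution can be absorbed into a finite set $Y'$. For (2), if $hty$ lies in the intersection, with $t \in \Lambda_J^+$, then (C2) bounds $m_\alpha(t)$ for $\alpha \in J \setminus J'$. The same bound gives (3).
\end{proof}

The characteristic function of a $K_0$-stable subset of $X$ acts on $\cF$ as an idempotent. Let $\cF_{\leq J} \subseteq \cF$ be the subspace of classes supported on $S(J, Y)$ for some $Y$. It is a subrepresentation by Lemma~\ref{lem-supports}(1), and $\cF_{\leq \Delta} = \cF$ by (C1). Put
\[
    \cF_{<J} = \sum_{J' \subsetneq J} \cF_{\leq J'} \, .
\]
Order the subsets of $\Delta$ linearly, refining inclusion, and filter $\cF$ by the partial sums of the $\cF_{\leq J}$. If $J'$ precedes $J$, then $J \cap J' \subsetneq J$. Lemma~\ref{lem-supports}(2) therefore shows that $\cF_{\leq J}$ meets the preceding partial sum exactly in $\cF_{<J}$. So the graded pieces are the quotients $\cF_{\leq J}/\cF_{<J}$.

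\subsection{The representation of germs}

For the rest of this section we fix $J$ and drop it from the notation for $P$, $M$, $N$, $\oN$ and $\Lambda$. We write $\fm$, $\fn$, $\on$ for the Lie algebras and put $\oN_x = \oN \cap G_x$.

The group $\Lambda$ acts freely on $\oN \backslash X$. Indeed, an element of $\Lambda \oN$ that fixes a point lies in a compact subgroup, and so does its image in $M$. Let $\cP \subseteq H^i_{\oN}(X)$ be the subspace of families supported on finitely many $\Lambda \oN$-orbits. Evaluation along $\Lambda y$ gives
\begin{equation} \label{eq-functions}
    \cP \, \cong \, \bigoplus_{y \in \Lambda \oN \backslash X} \Fun\bigl(\Lambda, H^i(\oN_y, k)\bigr) \, ,
\end{equation}
with $\Lambda$ acting by translation. The space $\cP$ is stable under $M$, and it is a smooth representation. To see this, let $Y$ be finite. A small open subgroup of $M$ fixes each $y \in Y$ and acts trivially on $H^i(\oN_y, k)$. As it commutes with $\Lambda$, it fixes every family supported on $\Lambda \oN Y$.

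Let $\cN \subseteq \cP$ be the subrepresentation of those $\varphi$ such that, for every $y \in X$, we have $\varphi(ty) = 0$ for $t \gg 0$. We define
\[
    \cG_J^i \, = \, \cP/\cN \, .
\]
For $J = \emptyset$ we have $\cN = 0$. In this case $\cG_\emptyset^i = 0$ for $i > 0$, and $\cG_\emptyset^0 = \ind_K^G \one$ if $A_G$ is trivial.

\begin{lemma} \label{lem-direction}
    Let $Y \subseteq X$ be finite and $j \geq 0$. The following holds for $t \gg 0$. If $ty = g t' y'$ with $g \in K_0$, $t' \in \Lambda^+$ and $y, y' \in Y$, then $g$ and $g^{-1}$ lie in $U_j P = (U_j \cap \oN) P$.
\end{lemma}

\begin{proof}
    The element $t^{-1} g t'$ lies in a fixed compact set. By (C2) the operator $\Ad(t'^{-1} t)$ and its inverse are bounded, and hence so are $\Ad(t^{-1} g^{\pm 1} t)$.

    Take a sequence of such equations in which all $m_\alpha(t)$ with $\alpha \in J$ tend to infinity and $g$ converges to some $g_\infty$. For $v \in \fm \oplus \fn$ the vectors $\Ad(t^{-1}) v$ are bounded, and so are the vectors $\Ad(t^{-1}) \Ad(g) v$. Since $\Ad(t^{-1})$ expands $\on$, the $\on$-component of $\Ad(g) v$ tends to zero. Thus $g_\infty$ normalizes $\fm \oplus \fn$, so $g_\infty \in P$. The lemma follows because $K_0$ is compact and $U_j P$ is an open neighbourhood of $P$.
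\end{proof}

\begin{lemma} \label{lem-stabilizers}
    Let $y \in X$ and let $j$ be so large that $\fm \cap p^j L \subseteq L_y$. For $t \gg 0$ the point $x = ty$ has the following properties.
    \begin{enumerate}
        \item We have $\oN_x \subseteq U_{j+1}$ and $U_j x = (U_j \cap \oN) x$.
        \item The restriction $H^i(U_j \cap G_x, k) \to H^i(\oN_x, k)$ is surjective.
        \item Every class in its kernel restricts to zero on $U_{j+1} \cap G_x$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    We have $L_x = \Ad(t) L_y$. For $t \gg 0$ this lattice contains $\fm \cap p^j L$ and $\fn \cap p^j L$, while $\on \cap L_x \subseteq p^{j+1} L$. This gives (1), as well as
    \[
        p^l L \cap L_x \, = \, (\on \cap L_x) \oplus (\fm \cap p^l L) \oplus (\fn \cap p^l L) \qquad \text{for } l = j, j+1 \, .
    \]
    By \eqref{eq-lazard} the restriction in (2) is surjective. Its kernel is the degree $i$ part of the ideal generated by the linear forms that vanish on the first summand. These forms vanish on $p^{j+1} L \cap L_x$, because the other two summands are multiplied by $p$.
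\end{proof}

\subsection{The comparison map}

Let $c \in H^i_{U_j}(X)$ be supported on $S(J, Y)$. For every $y \in X$ and $t \gg 0$ the group $\oN_{ty}$ lies in $U_j$, so $c(ty)$ can be restricted to it.

\begin{lemma} \label{lem-germ}
    There is a unique element $\germ(c) \in \cG_J^i$ whose representatives $\varphi \in \cP$ satisfy, for every $y \in X$,
    \begin{equation} \label{eq-germ}
        \varphi(ty) \, = \, c(ty)|_{\oN_{ty}} \qquad \text{for } t \gg 0 \, .
    \end{equation}
    This defines a $P$-equivariant map $\germ \colon \cF_{\leq J}/\cF_{<J} \to \cG_J^i$, where $N$ acts trivially on the target.
\end{lemma}

\begin{proof}
    Uniqueness is clear. Choose one point $y$ in each $\Lambda \oN$-orbit. Define $\varphi(ty)$ by \eqref{eq-germ} when $\oN_{ty} \subseteq U_j$ and by zero otherwise, and extend $\oN$-equivariantly. For $u \in \oN$ we have $t u t^{-1} \in U_j$ for $t \gg 0$. As $c$ is $U_j$-equivariant, \eqref{eq-germ} then holds for all $y \in X$.

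    We check that only finitely many orbits have a nonzero germ. On the other orbits we may then replace $\varphi$ by zero. If the germ at $y$ is nonzero, there are equations $ty = g t' y'$ with $g \in K_0$, $t' \in \Lambda^+$, $y' \in Y$ and $t$ arbitrarily large. By Lemma~\ref{lem-direction}, applied to $Y \cup \{y\}$, we can write $g = u q$ with $u \in \oN \cap K$ and $q \in P \cap K_0$. Hence
    \[
        y \, \in \, \Lambda \oN \, (t'^{-1} q t') \, y' \, .
    \]
    The elements $t'^{-1} q t'$ range over a relatively compact set, which does not depend on $y$. This proves the finiteness.

    The germ does not change when $j$ is increased, and it vanishes on $\cF_{<J}$ by Lemma~\ref{lem-supports}(3). It is $M$-equivariant because $M$ centralizes $\Lambda$ and normalizes $\oN$.

    Finally let $v \in N$ and $x = ty$. For $t \gg 0$ we have $v \in G_x$. So $(vc)(x)|_{\oN_x}$ is the pullback of $c(x)$ along $u \mapsto v^{-1} u v$. Let $w \in \on \cap L_x$. Then $\Ad(v^{-1}) w - w$ lies in $p L_x$, because $v \in G_x$. It lies in $p^{j+1} L$ for $t \gg 0$, because $\on \cap L_x$ shrinks to zero. Thus $\Ad(v^{-1})$ and the inclusion agree modulo $p$ as maps $\on \cap L_x \to p^j L \cap L_x$. By \eqref{eq-lazard} we get $\germ(vc) = \germ(c)$.
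\end{proof}

\begin{theorem} \label{thm-filtration}
    The $G$-equivariant map
    \[
        \cF_{\leq J}/\cF_{<J} \longrightarrow \Ind_{P_J}^G \cG_J^i \, , \qquad c \mapsto \bigl(g \mapsto \germ(gc)\bigr)
    \]
    is an isomorphism. Consequently $\bbR^i \Ind_K^G \one$ has a finite filtration with graded pieces $\Ind_{P_J}^G \cG_J^i$ for $J \subseteq \Delta$, beginning with $J = \emptyset$.
\end{theorem}

\begin{proof}
    We first prove injectivity. Let $c \in H^i_{U_j}(X)$ be supported on $S(J, Y)$, with $\germ(gc) = 0$ for all $g \in K_0$. We may assume that $\fm \cap p^j L \subseteq L_y$ for all $y \in Y$. The $K_0$-orbit of $c$ in $H^i_{U_j}(X)$ is finite. For $t \gg 0$, uniformly in $g \in K_0$ and $y \in Y$, the class $(gc)(ty)$ therefore restricts to zero on $\oN_{ty}$.

    By Lemma~\ref{lem-stabilizers}(3), the image of $c$ in $H^i_{U_{j+1}}(X)$ then vanishes at all points $g^{-1} t y$ with $t \gg 0$. The remaining points of $S(J, Y)$ lie in $\bigcup_{\alpha \in J} S(J \setminus \{\alpha\}, Y')$ for a finite set $Y'$. Hence $c \in \cF_{<J}$.

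    For surjectivity, let $\varphi \in \cP$ be supported on $\Lambda \oN Y$, where the points of the finite set $Y$ lie in distinct $\Lambda \oN$-orbits. For large $j$ let $f_{j, \varphi} \in \Ind_P^G \cG_J^i$ be the right $U_j$-invariant function with support in $P U_j$ whose value at $1$ is the class of $\varphi$. The translates of these functions span $\Ind_P^G \cG_J^i$, and we may require $j$ to be as large as we like in terms of $\varphi$. So assume that $\fm \cap p^j L \subseteq L_y$ for $y \in Y$.

    The points $ty$ with $y \in Y$ and $t \gg 0$ lie in distinct $\oN$-orbits, hence in distinct $U_j$-orbits by Lemma~\ref{lem-stabilizers}(1). By Lemma~\ref{lem-stabilizers}(2) there is a family $c \in H^i_{U_j}(X)$, supported on these $U_j$-orbits, such that $c(ty)$ lifts $\varphi(ty)$. Its support lies in $S(J, Y) \cap \Lambda \oN Y$, and $\germ(c)$ is the class of $\varphi$.

    Suppose that $g \in K_0$ and $\germ(gc) \neq 0$. For some $y' \in X$ and arbitrarily large $t'$ we then have $t' y' = g u t y$ with $u \in U_j$, $t \in \Lambda^+$ and $y \in Y$. Lemma~\ref{lem-direction} gives $g \in P U_j$. As $G = P K_0$, the image of $c$ is $f_{j, \varphi}$.
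\end{proof}

\section{Maps into the Representations of Germs} \label{sec-germs}

We keep $J$ and $i$ fixed. Let $\cC_J^i \subseteq \cP$ be the subrepresentation of the families supported on finitely many $\oN$-orbits. Under \eqref{eq-functions} these are the functions with finite support.

\begin{lemma} \label{lem-compact}
    The representation $\cC_J^i$ is a finite direct sum of copies of $\ind_{K \cap M}^M \one$. For $J = \emptyset$ and $i = 0$ it is $\ind_K^G \one$.
\end{lemma}

\begin{proof}
    As $G = \oP K_0$ and $K$ is normal in $K_0$, the group $\oP$ has finitely many orbits on $X$, and each contains a point $x$ with $G_x = K$. The stabilizer of $\oN x$ in $M$ is $K \cap M$. By \eqref{eq-lazard} it acts trivially on the finite-dimensional space $H^i(K \cap \oN, k)$.
\end{proof}

\begin{lemma} \label{lem-vanishing}
    Let $t \in \Lambda$. Let $W \in \cD(M)$ be a complex on whose cohomology $t$ acts locally finitely. Let $E$ be an $M$-representation on which every nonzero polynomial in $t$ acts invertibly. Then $\bbR\Hom_M(W, E) = 0$.
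\end{lemma}

\begin{proof}
    Since $t$ is central, the representations with the property of $E$ form a full abelian subcategory. Its inclusion is exact and has the exact left adjoint $(-) \otimes_{k[t]} k(t)$, so it preserves injective objects. Choose an injective resolution $I^\bullet$ of $E$ in this subcategory. Then
    \[
        \Hom_M^\bullet(W, I^\bullet) \, = \, \Hom_M^\bullet\bigl(W \otimes_{k[t]} k(t), I^\bullet\bigr) \, ,
    \]
    and $W \otimes_{k[t]} k(t)$ is acyclic.
\end{proof}

\begin{prop} \label{prop-shift}
    Let $W \in \cD(M)$ be a complex on whose cohomology $A_M$ acts locally finitely. Then for all $a$ we have
    \[
        \Ext_M^a(W, \cG_J^i) \, \cong \, \Ext_M^{a + r_J}(W, \cC_J^i) \, .
    \]
\end{prop}

\begin{proof}
    Choose a basis $t_1, \dotsc, t_{r_J}$ of $\Lambda$ consisting of the $z_\alpha$ with $\alpha \in J$, in this order first, followed by a basis of $\Lambda_\emptyset$. By \eqref{eq-functions} we regard the elements of $\cP$ as finite collections of functions on $\bbZ^{r_J}$.

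    The condition that their support be bounded above, or bounded below, in a given coordinate does not depend on the base points $y$. It therefore defines an $M$-subrepresentation. On such a subrepresentation the action of the corresponding $t_l$ extends to an action of $k((t_l))$ or $k((t_l^{-1}))$. This action preserves all conditions on the support that involve only the other coordinates.

    For $l \leq |J|$ let $\cQ_l \subseteq \cP$ be defined by the condition that the support be bounded above in the $l$-th coordinate. Then $\cN = \sum_l \cQ_l$. The partial sum $\cQ_1 + \dotsb + \cQ_{l-1}$ consists of the functions that vanish when the first $l - 1$ coordinates are all large. Its intersection with $\cQ_l$ is thus a $k(t_l)$-subspace. So the graded pieces of $\cN$ for the filtration by partial sums satisfy the hypothesis of Lemma~\ref{lem-vanishing}, and we get
    \[
        \bbR\Hom_M(W, \cP) \, \simeq \, \bbR\Hom_M(W, \cG_J^i) \, .
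    \]

    Now let $\cP_l \subseteq \cP$ consist of the functions whose support is bounded in the first $l$ coordinates. Thus $\cP_0 = \cP$ and $\cP_{r_J} = \cC_J^i$. Let $\cP_l^+, \cP_l^- \subseteq \cP_{l-1}$ be the subrepresentations where the support is bounded below, respectively above, in the $l$-th coordinate. The sequence
    \[
        0 \longrightarrow \cP_l \longrightarrow \cP_l^+ \oplus \cP_l^- \longrightarrow \cP_{l-1} \longrightarrow 0
    \]
    is exact, and Lemma~\ref{lem-vanishing} applies to its middle term. Hence
    \[
        \Ext_M^a(W, \cP_{l-1}) \, \cong \, \Ext_M^{a+1}(W, \cP_l) \, ,
    \]
    and the claim follows by iteration.
\end{proof}

\section{Admissibility and Duality}

By Theorem~\ref{thm-filtration} and truncation, the bounded complex $\bbR\Ind_K^G \one$ is a finite successive extension in $\cD(G)$ of the objects $\Ind_{P_J}^G \cG_J^i[-i]$, starting with $\cG_\emptyset^0$. For every $V \in \cD(G)$, adjunction and (R2) give
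\begin{equation} \label{eq-total}
    \Ext_G^a\bigl(V, \bbR\Ind_K^G \one\bigr) \, \cong \, H^{n-a}(K, V)^* \, .
\end{equation}
If $V$ is Jacquet-finite, then adjunction and Proposition~\ref{prop-shift} give
\begin{equation} \label{eq-pieces}
    \Ext_G^a\bigl(V, \Ind_{P_J}^G \cG_J^i\bigr) \, \cong \, \Ext_{M_J}^{a + r_J}\bigl(\bbL_{P_J}^G V, \cC_J^i\bigr) \, \cong \, \Ext_G^{a + r_J}\bigl(V, \Ind_{P_J}^G \cC_J^i\bigr) \, .
\end{equation}

\subsection{The admissibility criterion}

\begin{theorem} \label{thm-criterion}
    Let $V \in \cD(G)$ be of finite type. Then $V$ has admissible cohomology if and only if it has locally admissible cohomology, if and only if it is Jacquet-finite.
\end{theorem}

\begin{proof}
    Suppose that $V$ has locally admissible cohomology. By \cite[Lemma 5.2]{hms}, the groups $H^a(N_0, V)$ are locally finite for the Hecke action of the positive elements of $A_M$. Hence $V$ is Jacquet-finite by \eqref{eq-jacquet}.

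    Now suppose that $V$ is Jacquet-finite. The representations $\Ind_{P_J}^G \cC_J^i$ have countable dimension by Lemma~\ref{lem-compact}. So the groups in \eqref{eq-pieces} have countable dimension by Lemma~\ref{lem-countable}, and by d\'evissage so do the groups in \eqref{eq-total}. The dual of an infinite-dimensional vector space has uncountable dimension. Therefore all $H^a(K, V)$ are finite-dimensional, and $V$ has admissible cohomology by (R3).
\end{proof}

In rank one every finitely presented representation is of finite type, and one of the conditions is redundant. We spell this out for $\mathrm{SL}_2$. Here \emph{finitely presented} means that the representation is the cokernel of a map between small inductions of finite-dimensional representations.

\begin{cor} \label{cor-sl2}
    Let $G = \mathrm{SL}_2(F)$, let $P = MN$ be a Borel subgroup and put $d = [F : \Qp]$. A finitely presented representation $V$ is admissible if and only if $H^{-a}(\bbL_P^G V)$ is finite-dimensional for $0 \leq a < d$. In particular, a finitely presented representation of $\mathrm{SL}_2(\Qp)$ is admissible if and only if $V_N$ is finite-dimensional.
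\end{cor}

\begin{proof}
    Let $I$ be the stabilizer of an edge of the tree and let $I_0, I_1$ be the stabilizers of its vertices. For a finite-dimensional $I$-subrepresentation $D \subseteq V$ let $D_l$ be its span under $I_l$. Since $G$ is the amalgam of $I_0$ and $I_1$ over $I$, the representation $V$ is the filtered colimit of the cokernels of the injective maps
    \[
        \ind_I^G D \longrightarrow \ind_{I_0}^G D_0 \oplus \ind_{I_1}^G D_1 \, .
    \]
    For large $D$ the cokernel surjects onto $V$ and onto the later cokernels, and the kernel of the map to $V$ is finitely generated. So the cokernel equals $V$ for large $D$, and $V$ is of finite type.

    The restriction to $P$ of each of these small inductions is a finite sum of representations $\ind_Q^P W$, with $Q \subseteq P$ compact open and $W$ finite-dimensional. Let $Q'$ be the image of $Q$ in $M$. By transitivity of left adjoints and Poincar\'e duality for $Q \cap N \cong \bbZ_p^d$, such a summand contributes $\ind_{Q'}^M H^{d-a}(Q \cap N, W)$ in degree $-a$, up to a twist.

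    Let $z$ generate $\Lambda_\Delta$. These contributions are free of finite rank over $k[z^{\pm 1}]$. The alternating sum of their ranks is zero, because $\sum_a (-1)^a \dim H^a(\bbZ_p^d, W) = 0$. It follows that the $H^{-a}(\bbL_P^G V)$ are finitely generated over $k[z^{\pm 1}]$ and that the alternating sum of their ranks is zero. If they are finite-dimensional for $a < d$, then the one for $a = d$ is therefore finite-dimensional too, and Theorem~\ref{thm-criterion} applies. Conversely, if $V$ is admissible, then they are finitely generated and locally finite, hence finite-dimensional.
\end{proof}

For example, let $\sigma$ be an irreducible representation of $\mathrm{GL}_2(\bbZ_p)\Qp^\times$, let $T$ be the Hecke operator of \cite{bl} on its compact induction to $\mathrm{GL}_2(\Qp)$, and let $\lambda \in k$. The cokernel of $T - \lambda$ is finitely presented over $\mathrm{SL}_2(\Qp)$. Its Jacquet module is finite-dimensional, because the Satake transform of $T$ is a non-constant Laurent polynomial. It is therefore admissible, as was shown in \cite{bl} and \cite{bre}.

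\subsection{Extensions of admissible representations}

\begin{theorem} \label{thm-finite}
    Let $V$ be a bounded complex with admissible cohomology and let $C \in \cD(G)$ be perfect. Then $\bigoplus_a \Ext_G^a(V, C)$ is finite-dimensional.
\end{theorem}

\begin{proof}
    We argue by induction on the semisimple rank of $G$. By (R1) we may assume that $C = \ind_K^G \one$. The complexes $\bbL_{P_J}^G V$ are bounded with admissible cohomology, so $V$ is Jacquet-finite.

    For $J \neq \emptyset$ the sum over $a$ of the groups in \eqref{eq-pieces} is finite-dimensional, by Lemma~\ref{lem-compact} and the induction hypothesis for $M_J$. The same holds for the groups in \eqref{eq-total} by (R3). It therefore holds for the only remaining piece of $\bbR\Ind_K^G \one$, which is $\cG_\emptyset^0$. Finally $\Ext_G^a(V, \cG_\emptyset^0) \cong \Ext_G^{a + r_\emptyset}(V, \ind_K^G \one)$ by \eqref{eq-pieces}.
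\end{proof}

\subsection{Cuspidal complexes}

\begin{theorem} \label{thm-cuspidal}
    Suppose that $G$ has compact centre and let $V \in \cD(G)$ be cuspidal. Let $U \subseteq G$ be a compact open subgroup without elements of order $p$ and let $W$ be a finite-dimensional $U$-representation. Then $\ind_U^G W \to \bbR\Ind_U^G W$ induces an equivalence
    \[
        \bbR\Hom_G\bigl(V, \ind_U^G W\bigr) \, \simeq \, \bbR\Hom_U(V, W) \, .
    \]
\end{theorem}

\begin{proof}
    After shrinking $L$ we may assume that $K \subseteq U$. By Theorem~\ref{thm-filtration}, the cone of $\ind_K^G \one \to \bbR\Ind_K^G \one$ is a finite successive extension of shifts of representations induced from proper parabolic subgroups. The functor $\bbR\Hom_G(V, -)$ vanishes on these by adjunction. This proves the claim for $W = \ind_K^U \one = \Ind_K^U \one$.

    The objects of $\cD(U)$ for which the claim holds form a thick subcategory, so by (R1) it holds for all perfect complexes. The group $U$ has finite $p$-cohomological dimension \cite{ser}, and hence every finite-dimensional $U$-representation is perfect.
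\end{proof}

For perfect cuspidal complexes, cohomological duality therefore agrees with Kohlhaase's derived smooth duality \cite{koh}.

\begin{cor}
    Suppose that $G$ has compact centre and let $V$ be perfect and cuspidal. Then $V$ has admissible cohomology, and for all $a$ we have
    \[
        \Ext_G^a\bigl(V, C_c^\infty(G, k)\bigr) \, \cong \, \colim_j \Ext_{U_j}^a(V, \one) \, .
    \]
\end{cor}

\begin{proof}
    The first claim is Theorem~\ref{thm-criterion}. For the second, write $C_c^\infty(G, k) = \colim_j \ind_{U_j}^G \one$. Since $V$ is compact, we may apply Theorem~\ref{thm-cuspidal} to each term. The transition maps correspond to restriction from $U_j$ to $U_{j+1}$.
\end{proof}

\end{document}
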